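\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem \ref{thm:lp}}
\newtheorem*{thmB}{Theorem \ref{thm:euclid}}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\numberwithin{prop}{section}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\al}{\alpha}
\newcommand{\LOG}{\operatorname{LOG}}
\newcommand{\vol}{\operatorname{vol}}

\title[Covolumes of groups of units]{Covolumes of groups of units and Bertrand's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound from below the $\ell^p$ norm of the exterior product of $q$ independent units in a number field of degree $d$. Rodriguez Villegas conjectured that for $p=1$ this norm grows exponentially with $q$, uniformly in the field. Bertrand's problem concerns $p=2$, beyond which no uniform bound is possible. We prove exponential growth in every rank $q\geq 2$ for all $p\leq 1.96$. For $p=2$ we prove it when $q\geq\max\{3,10^{-7}d\}$, and in the other ranks $q\geq 3$ we lose at most a factor $(\log (d/q))^{q/2}$. The proofs combine the product formula with the linear programming bound for spherical codes.
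\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be a number field of degree $d$. For each place $v$ of $K$, let $d_v=[K_v:\bQ_v]$, and let $|\cdot|_v$ extend the standard absolute value of $\bQ_v$. The \emph{Weil height} of $\al\in K^\times$ is
\[
 h(\al)=\frac1d\sum_v d_v\log\max\{1,|\al|_v\}=\frac1{2d}\sum_v d_v\bigl|\log|\al|_v\bigr|.
\]
If $K$ has $n$ archimedean places, then the \emph{logarithmic embedding}
\[
 \LOG u=(d_v\log|u|_v)_{v\mid\infty}\in\bR^n
\]
maps the units of $K$ onto a lattice, and $\|\LOG u\|_1=2d\,h(u)$. To multiplicatively independent units $u_1,\ldots,u_q$ we attach the exterior product
\[
 \omega=\LOG u_1\wedge\cdots\wedge\LOG u_q .
\]
Its coordinates $\omega_I$ are the $q\times q$ minors of the matrix with columns $\LOG u_i$, and we write $\|\omega\|_p=(\sum_I|\omega_I|^p)^{1/p}$. This depends only on the group generated by the $u_i$, and $\|\omega\|_2$ is the Euclidean covolume of that group. The symbols $K,d,q,\omega$ keep these meanings throughout.

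In rank one, a lower bound for $\|\omega\|_1$ independent of $K$ is Lehmer's conjecture. In maximal rank, $\|\omega\|_p$ is $n^{1/p}$ times the regulator, which grows exponentially with $d$ by Zimmert's theorem \cite{Z}. Bertrand \cite{B} asked whether, for each $q\geq2$, the covolume $\|\omega\|_2$ is bounded away from zero independently of $K$. Rodriguez Villegas (see \cite{CFS}) later conjectured that $\|\omega\|_1\geq c_0c_1^q$ with absolute constants $c_0>0$ and $c_1>1$. We place the two problems in one family.

\begin{conj}[$\ell^p$ covolume conjectures]\label{conj}
 For $1\leq p\leq 2$ there are constants $c_0>0$ and $c_1>1$ such that
 \begin{equation}\tag{$*_p$}\label{eqn:star}
  \|\omega\|_p\geq c_0\,c_1^{\,q}
 \end{equation}
 for every number field and every system of $q\geq2$ independent units in it.
\end{conj}

\noindent The assertion becomes stronger as $p$ increases. For $p=1$ it is the conjecture of Rodriguez Villegas for subgroups of rank at least two. For $p=2$ it is a form of Bertrand's problem which is uniform in the rank. For every $p>2$ it is false (Example \ref{ex:fail}).

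Amoroso and David \cite{AD1} answered Bertrand's question for each fixed $q\geq3$, with a constant depending on $q$, and returned to both problems in \cite{AD2}. Their method applies to ranks which are small compared with the degree. At the other extreme, Friedman and Skoruppa \cite{FS} treated the relative units of extensions of large degree, and Chinburg, Friedman and Sundstrom \cite{CFS} extended their analytic method to subgroups containing such a group of relative units. For totally real fields the problem is much easier, because the height is bounded away from zero; see \cite{CF}. The relation of $\|\omega\|_1$ to products of heights is studied in \cite{V,AV}.

The aim of this paper is to treat arbitrary subgroups in arbitrary fields. Our main result is the following.

\begin{thm}\label{thm:lp}
 Conjecture \ref{conj} is true for $1\leq p\leq 49/25$. More precisely, there is an absolute constant $c>0$ such that for these $p$ and all $q\geq2$,
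 \[
  \|\omega\|_p\geq c\,(1.02)^{q/2}.
 \]
\end{thm}

\noindent In the Euclidean norm itself we obtain:

\begin{thm}\label{thm:euclid}
 There is an absolute constant $c>0$ such that for all $q\geq3$,
 \[
  \|\omega\|_2\geq c\,\min\Bigl\{1.02,\ \frac{20}{2+\log(d/q)}\Bigr\}^{q/2}.
 \]
 In particular, $(*_2)$ holds for all subgroups of rank $q\geq\max\{3,10^{-7}d\}$.
\end{thm}

\noindent For every $p<2$, the base of the exponential tends to infinity with $d/q$:

\begin{thm}\label{thm:growth}
 There is an absolute constant $c>0$ such that for $1\leq p\leq2$ and $q\geq3$,
 \[
  \|\omega\|_p\geq\left(\frac{c\,(d/q)^{2/p-1}}{2+\log(d/q)}\right)^{q/2}.
 \]
\end{thm}

These results fall short of Conjecture \ref{conj} in the interval $49/25<p\leq2$, and in particular Bertrand's question for $q=2$ remains open. We prove nothing in rank one. Nor do we consider elements of the exterior power which are not decomposable, although the formulation in \cite{CFS} allows them.

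All three theorems rest on a count of numbers of small height. Loher and Masser \cite{LM} showed that for $d\geq2$ the field $K$ has at most $68(d\log d)e^{2\eta d}$ elements of height at most $\eta$. An exponent which is linear in $\eta$ is suited to the $\ell^1$ norm. To approach the $\ell^2$ norm one needs an exponent which is nearly quadratic, and we prove:

\begin{thm}\label{thm:count}
 If $d^{-1/2}\leq\eta\leq1/100$, then
 \[
  \#\{\al\in K^\times: h(\al)\leq\eta\}\leq\exp\bigl(24\,d\,\eta^2\log(1/\eta)\bigr).
 \]
\end{thm}

\noindent The reason for the square is as follows. The arguments of the conjugates of $\al$ determine a point on a sphere in $\bR^d$. By the product formula, the inner product of two such points is at most about $h(\al/\beta)$, up to a positive semidefinite error. The linear programming bound for spherical codes tolerates such an error, and it is nearly quadratic in the inner product.

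The positivity of the Fourier coefficients of local heights is a familiar tool, used for instance by Hindry and Silverman \cite{HS}. The linear programming bound is due to Delsarte, Goethals and Seidel \cite{DGS} and to Kabatiansky and Levenshtein \cite{KL}, and we follow its spectral form \cite{BN}. Helfgott and Venkatesh \cite{HV} applied it to count points of small height on elliptic curves; their codes lie in the Mordell--Weil lattice, whereas ours lie in $K\otimes\bR$.

The paper is organized in three further sections. In Section \ref{sect:codes} we prove the counting inequality and Theorem \ref{thm:count}. In Section \ref{sect:reduce} we dispose of small ranks and compare the various norms of $\omega$. Theorems \ref{thm:lp}, \ref{thm:euclid} and \ref{thm:growth} are then proved in Section \ref{sect:covolumes}.

\section{Heights and spherical codes}\label{sect:codes}

We call a real symmetric kernel \emph{positive} if all of its finite matrices are positive semidefinite. Recall that sums and pointwise products of positive kernels are positive, and that $\sum_{i,j}A_{ij}B_{ij}\geq0$ for positive semidefinite matrices $A$ and $B$.

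\subsection{A positive kernel}
Fix $0<\tau<1$. For $z,w\in\bC^\times$ write $s=\log|z|$, $t=\log|w|$ and $\theta=\arg(z/w)$, and define
\[
 G(z,w)=-\log\bigl|1-\tau e^{-|s-t|}e^{i\theta}\bigr|,\qquad \psi(z)=e^{-|s|}\frac{z}{|z|}.
\]
The kernel $G$ depends only on $z/w$, and $G(z,z)=-\log(1-\tau)$.

\begin{lemma}\label{lemma:positive}
 The kernel $G(z,w)-\tau\operatorname{Re}\bigl(\psi(z)\overline{\psi(w)}\bigr)$ is positive on $\bC^\times$.
\end{lemma}
\begin{proof}
 On expanding the logarithm, we see that this kernel is
 \[
  \tau\bigl(e^{-|s-t|}-e^{-|s|}e^{-|t|}\bigr)\cos\theta+\sum_{j\geq2}\frac{\tau^j}{j}e^{-j|s-t|}\cos j\theta .
 \]
 Each $\cos j\theta$ is a positive kernel. The unit vectors $\phi_s(x)=\sqrt2\,e^{s-x}\mathbf 1_{x\geq s}$ of $L^2(\bR)$ satisfy $\langle\phi_s,\phi_t\rangle=e^{-|s-t|}$, so $e^{-|s-t|}$ and its powers are positive. Finally, $e^{-|s-t|}-e^{-|s|}e^{-|t|}$ is the inner product of the projections of $\phi_s$ and $\phi_t$ to the orthogonal complement of $\phi_0$, so it is positive too.
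\end{proof}

From now on $\sigma$ runs over the $d$ embeddings of $K$ into $\bC$.

\begin{lemma}\label{lemma:liouville}
 If $\al,\beta\in K^\times$ are distinct, then
 \[
  \frac1d\sum_\sigma G(\sigma\al,\sigma\beta)\leq h(\al/\beta)+\frac12\log\frac1\tau .
 \]
\end{lemma}
\begin{proof}
 For $|\zeta|\leq1$ we have $|1-\tau\zeta|^2-\tau|1-\zeta|^2=(1-\tau)(1-\tau|\zeta|^2)\geq0$. Hence for $z\neq w$,
 \[
  G(z,w)\leq\log\frac{\max\{|z|,|w|\}}{|z-w|}+\frac12\log\frac1\tau .
 \]
 By the product formula,
 \[
  d\,h(\al/\beta)=\sum_v d_v\log\frac{\max\{|\al|_v,|\beta|_v\}}{|\al-\beta|_v}.
 \]
 The terms at the finite places are nonnegative, and the claim follows on dropping them.
\end{proof}

\subsection{The linear programming bound}
For integers $d\geq3$, $k\geq1$ and $2\leq l\leq k+1$, put
\begin{equation}\label{eqn:lambda}
 \lambda(k,l)=2\cos\Bigl(\frac{\pi}{l+1}\Bigr)\sqrt{\frac{k-l+2}{d+4k}} .
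\end{equation}

\begin{lemma}\label{lemma:LP}
 Let $\xi_1,\ldots,\xi_N$ be unit vectors in $\bR^d$, and let $T$ be a symmetric matrix such that $(T_{ij}-\langle\xi_i,\xi_j\rangle)$ is positive semidefinite. Suppose that $T_{ii}\leq M$ for all $i$ and $T_{ij}\leq s$ for all $i\neq j$, where $0\leq s<\lambda=\lambda(k,l)$. Then
 \[
  N\leq\frac{M}{\lambda-s}\binom{d+k}{k}.
 \]
\end{lemma}
\begin{proof}
 Let $p_0,p_1,\ldots$ be the orthonormal polynomials, with positive leading coefficients, for the weight $(1-X^2)^{(d-3)/2}$ on $[-1,1]$. These are the Gegenbauer polynomials. We have $p_r(1)>0$, and by the addition formula for spherical harmonics $p_r(\langle\xi,\xi'\rangle)$ is a positive kernel on the unit sphere \cite{DGS}. They satisfy
 \[
  Xp_r=a_{r+1}p_{r+1}+a_rp_{r-1},\qquad a_0=0,\qquad a_r^2=\frac{r(r+d-3)}{(2r+d-2)(2r+d-4)}\quad(r\geq1).
 \]
 The denominator is at most $(2r+d-3)^2\leq(r+d-3)(4r+d-3)$, so $a_r^2\geq r/(d+4r)$.

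 Put $\gamma_r=\sin\bigl(\pi(k+1-r)/(l+1)\bigr)$ for $k-l+1\leq r\leq k$ and $\gamma_r=0$ otherwise, and let $F=\sum_r\gamma_rp_r$. The coefficient of $p_r$ in $XF$ is $a_r\gamma_{r-1}+a_{r+1}\gamma_{r+1}\geq0$. When $k-l+1\leq r\leq k$, only the $a_j$ with $k-l+2\leq j\leq k$ contribute to it, so it is at least
 \[
  \sqrt{\frac{k-l+2}{d+4k}}\,(\gamma_{r-1}+\gamma_{r+1})=\lambda\gamma_r .
 \]
 Thus both $F$ and $(X-\lambda)F$ are nonnegative combinations of the $p_r$.

 Write $F_{ij}=F(\langle\xi_i,\xi_j\rangle)$. The matrices $(F_{ij})$, $(F_{ij}^2)$ and $((\langle\xi_i,\xi_j\rangle-\lambda)F_{ij})$ are positive semidefinite, and therefore
 \[
  \lambda\sum_{i,j}F_{ij}^2\leq\sum_{i,j}\langle\xi_i,\xi_j\rangle F_{ij}^2\leq\sum_{i,j}T_{ij}F_{ij}^2\leq s\sum_{i,j}F_{ij}^2+NMF(1)^2 .
 \]
 The matrix $(F_{ij})$ has trace $NF(1)>0$. Its rank is at most $\binom{d+k}{k}$, the dimension of the space of polynomials of degree at most $k$ on $\bR^d$. The Cauchy--Schwarz inequality, applied to its eigenvalues, gives $\sum_{i,j}F_{ij}^2\geq N^2F(1)^2/\binom{d+k}{k}$, and the lemma follows.
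\end{proof}

\subsection{Main counting inequality and proof of Theorem \ref{thm:count}}
We now combine the three lemmas. The matrix $P$ and the numbers $c_\sigma$ below will be needed only in Section \ref{sect:covolumes}.

\begin{prop}\label{prop:count}
 Suppose $d\geq3$, and let $\al_1,\ldots,\al_N\in K^\times$ be distinct. Let $\eta,b\geq0$, let $P$ be a positive semidefinite matrix, and let $c_\sigma=c_{\bar\sigma}$ be positive numbers, such that for all $i,j$,
 \[
  h(\al_i/\al_j)+P_{ij}\leq\eta\quad\text{and}\quad\frac1d\sum_\sigma\bigl|\log(|\sigma\al_i|/c_\sigma)\bigr|\leq b .
 \]
 If $s=(\eta+\frac1{2d})e^{2b+1/d}$ is less than $\lambda=\lambda(k,l)$, then
 \[
  N\leq\frac{e^{2b+1/d}(\eta+\log 2d)}{\lambda-s}\binom{d+k}{k}.
 \]
\end{prop}
\begin{proof}
 Take $\tau=e^{-1/d}$, so that $1-\tau\geq1/(2d)$, and put
 \[
  S_{ij}=P_{ij}+\frac1d\sum_\sigma G(\sigma\al_i,\sigma\al_j),\qquad x_i=\sqrt{\tau/d}\,\bigl(\psi(\sigma\al_i/c_\sigma)\bigr)_\sigma .
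 \]
 Then $S_{ii}\leq\eta+\log2d$, and $S_{ij}\leq\eta+1/(2d)$ for $i\neq j$ by Lemma \ref{lemma:liouville}.

 The $x_i$ lie in $\{x\in\bC^d:x_{\bar\sigma}=\overline{x_\sigma}\}$, which is a real Euclidean space of dimension $d$ under $\langle x,y\rangle=\sum_\sigma x_\sigma\overline{y_\sigma}$. Since $G(z/c,w/c)=G(z,w)$, Lemma \ref{lemma:positive} shows that $(S_{ij}-\langle x_i,x_j\rangle)$ is positive semidefinite. By the convexity of the exponential, $\|x_i\|_2^2\geq\tau e^{-2b}$. We may therefore apply Lemma \ref{lemma:LP} to $\xi_i=x_i/\|x_i\|_2$ and $T_{ij}=S_{ij}/(\|x_i\|_2\|x_j\|_2)$, with $M=e^{2b+1/d}(\eta+\log2d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
 The hypothesis forces $d\geq10^4$. The elements of height at most $\eta$ satisfy the conditions of Proposition \ref{prop:count} with $P=0$, $c_\sigma=1$, $b=2\eta$, and $2\eta$ in place of $\eta$. Since $1/(2d)\leq\eta/200$, we have $s\leq2.1\eta$. Take $l=2$ and $k=\lceil10\eta^2d\rceil\leq11\eta^2d$. Then $\lambda=\sqrt{k/(d+4k)}\geq3.1\eta$, so $\lambda-s\geq d^{-1/2}$. We also have $e^{4\eta+1/d}(2\eta+\log2d)\leq\sqrt d$. Hence
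 \[
  N\leq d\Bigl(\frac{e(d+k)}{k}\Bigr)^k\leq d\,\eta^{-2k}\leq d\,\eta^{-22\eta^2d}.
 \]
 Finally, $y=\eta^2d\geq1$ satisfies $y\leq e^{y-1}\leq\eta^{-2(y-1)}$, so that $d\leq\eta^{-2\eta^2d}$.
\end{proof}

\section{Reducing the covolume problem}\label{sect:reduce}

In this section and the next we write
\[
 \delta=q/d\in(0,1)\quad\text{and}\quad L=\log(1/\delta).
\]

\subsection{The $\ell^1$ norm as a volume}
Let
\[
 B=\Bigl\{x\in\bR^q:\Bigl\|\sum_i x_i\LOG u_i\Bigr\|_1\leq1\Bigr\}.
\]
If $r_v\in\bR^q$ denotes the row at $v$ of the matrix with columns $\LOG u_i$, then $B$ is the polar body of the zonotope $Z=\sum_v[-r_v,r_v]$, whose volume is $2^q\|\omega\|_1$. Reisner's theorem \cite{R} states that the product of the volumes of a centered zonoid in $\bR^q$ and its polar body is at least $4^q/q!$. As in \cite{V}, it follows that
\begin{equation}\label{eqn:reisner}
 \vol B\geq\frac{2^q}{q!\,\|\omega\|_1}.
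\end{equation}
Since $\omega$ has $\binom nq\leq(e/\delta)^q$ coordinates, H\"older's inequality gives
\begin{equation}\label{eqn:holder}
 \|\omega\|_p\geq(e/\delta)^{-q(1-1/p)}\|\omega\|_1 .
\end{equation}

\subsection{Reduction to large rank}
Amoroso and David \cite{AD1} proved that for each $r\geq1$ there are constants $c(r),\kappa(r)>0$ such that multiplicatively independent elements $\al_1,\ldots,\al_r$ of a number field of degree $d$ satisfy
\begin{equation}\label{eqn:AD}
 h(\al_1)\cdots h(\al_r)\geq\frac{c(r)}{d\,(\log3d)^{\kappa(r)}}.
\end{equation}
We need only $r=2$ and $r=3$. The following proposition is their argument for Bertrand's question, with the dependence on $q$ recorded.

\begin{prop}\label{prop:small}
 There is an absolute constant $c>0$ with the following properties.
 \begin{enumerate}
  \item If $q\geq3$, then $\|\omega\|_1\geq(c\,d^{11/18}/q)^q$ and $\|\omega\|_2\geq(c\,d^{1/9}q^{-1/2})^q$.
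  \item If $q=2$ and $1\leq p\leq49/25$, then $\|\omega\|_p\geq c$.
 \end{enumerate}
\end{prop}
\begin{proof}
 Let $\mu_1\leq\cdots\leq\mu_q$ be the successive minima of $B$ with respect to $\bZ^q$. There are independent units of $K$ with heights $\mu_i/(2d)$. By Minkowski's second theorem and \eqref{eqn:reisner},
 \[
  \mu_1\cdots\mu_q\leq q!\,\|\omega\|_1 .
 \]
 If $q\geq3$, then \eqref{eqn:AD} gives $\mu_1\mu_2\mu_3\gg d^2(\log3d)^{-\kappa(3)}\gg d^{11/6}$. As $\mu_1\cdots\mu_q\geq(\mu_1\mu_2\mu_3)^{q/3}$, we get the first bound in (1), and \eqref{eqn:holder} gives the second. If $q=2$, we find in the same way that $\|\omega\|_1\gg d(\log3d)^{-\kappa(2)}$. Then \eqref{eqn:holder} gives $\|\omega\|_p\gg d^{2/p-1}(\log3d)^{-\kappa(2)}$, and $2/p-1\geq1/49$.
\end{proof}

This will suffice when $d$ is bounded or $q\leq d^{1/9}$.

\subsection{Coordinate weights}
Let $W\subset\bR^n$ be the span of the vectors $\LOG u_i$, and let $\Pi$ be the matrix of the orthogonal projection onto $W$. Its diagonal entries $\pi_v$ lie in $[0,1]$ and have sum $q$. We measure how evenly they are spread in two ways.

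\begin{defn}
 With the convention $0\log(1/0)=0$, we put
 \[
  m=\sum_{v\mid\infty}\sqrt{\pi_v},\qquad t=\frac{m^2}{qd},\qquad E=\frac1q\sum_{v\mid\infty}\pi_v\log\frac1{\pi_v}.
 \]
\end{defn}

Clearly $E\geq0$, and $t\leq1$ by the Cauchy--Schwarz inequality. A large value of $E$ makes $\|\omega\|_p$ large compared with $\|\omega\|_2$. A small value of $E$ compared with $L$ makes $t$ small, which will improve our bound for $\|\omega\|_2$.

\begin{lemma}\label{lemma:entropy}
 For $1\leq p\leq2$ we have $\|\omega\|_p^{2/q}\geq\|\omega\|_2^{2/q}\,e^{(2/p-1)E}$.
\end{lemma}
\begin{proof}
 The numbers $\nu(I)=\omega_I^2/\|\omega\|_2^2$ form a probability measure on the sets $I$ of $q$ archimedean places. Let $U$ be an $n\times q$ matrix whose columns are an orthonormal basis of $W$. Then $\nu(I)=(\det U_I)^2$ is the principal minor at $I$ of $\Pi=UU^{T}$, so Hadamard's inequality gives $\nu(I)\leq\prod_{v\in I}\pi_v$. If $U'$ is obtained from $U$ by deleting the row at $v$, the Cauchy--Binet formula gives $\sum_{I\not\ni v}\nu(I)=\det(U'^{T}U')=1-\pi_v$. Therefore
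 \[
  \sum_I\nu(I)\log\frac1{\nu(I)}\geq\sum_I\nu(I)\sum_{v\in I}\log\frac1{\pi_v}=qE .
 \]
 By Jensen's inequality, $\|\omega\|_p^p/\|\omega\|_2^p=\sum_I\nu(I)^{p/2}\geq e^{(1-p/2)qE}$.
\end{proof}

\begin{lemma}\label{lemma:t}
 We have $t\leq(E+2)/(L+2)$.
\end{lemma}
\begin{proof}
 Let $g(y)=2+\log(1/y)$ and $f=1/g$ on $(0,1]$, and put $f(0)=0$. Then $f''=(2-g)/(y^2g^3)\leq0$, so $f$ is concave on $[0,1]$. Adjoining $d-n$ zeros to the $\pi_v$, we find that $\sum_v f(\pi_v)\leq d\,f(q/d)=d/(L+2)$. The Cauchy--Schwarz inequality now gives
 \[
  m^2\leq\Bigl(\sum_{\pi_v>0}\pi_vg(\pi_v)\Bigr)\Bigl(\sum_v f(\pi_v)\Bigr)\leq q(E+2)\,\frac{d}{L+2}.\qedhere
 \]
\end{proof}

\section{The $\ell^p$ covolumes}\label{sect:covolumes}

\subsection{Explicit values}
For $x>0$ put
\[
 \Phi(x)=(1+x)\log(1+x)-x\log x .
\]
This function is increasing and concave, it tends to $0$ with $x$, and $\binom{d+k}{k}\leq e^{d\Phi(k/d)}$. Define the increasing function $\eta(x)>0$ by
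\begin{equation}\label{eqn:eta}
 \eta(x)\,e^{2\sqrt2\,\eta(x)}=2\sqrt{\frac{x}{1+4x}} .
\end{equation}

\begin{lemma}\label{lemma:numerics}
 Let $x$ be the solution of $\Phi(x)=2\delta/5$. Then $x<0.13$, $\eta(x)<0.3$, and
 \[
  \frac{4\pi e^{1/5}\eta(x)^2}{\delta}\geq\min\Bigl\{1.029,\ \frac{20.7}{L+2}\Bigr\}.
 \]
\end{lemma}
\begin{proof}
 The first two claims hold because $\Phi(0.13)>0.4$ and $\eta(0.13)<0.3$. The functions
 \[
  a(x)=\frac{\eta(x)^2}{x}=\frac{4e^{-4\sqrt2\,\eta(x)}}{1+4x},\qquad w(x)=\frac{\Phi(x)}{x}
 \]
 are both decreasing. The quantity to be estimated is $\frac{8\pi}5e^{1/5}a(x)/w(x)\geq6.13\,a(x)/w(x)$. We use the following bounds, in which the lower bounds for $\eta$ are checked by substitution in \eqref{eqn:eta}.
 \[
 \begin{array}{c|ccccc}
  x & 0.13 & 0.1 & 0.055 & 0.012 & 0.00012\\ \hline
  \eta(x)\geq & 0.271 & 0.257 & 0.2245 & 0.1425 & 0.0206\\
  a(x)\geq & 0.564 & 0.660 & 0.916 & 1.692 & 3.536\\
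  w(x)\leq & & 3.352 & 3.928 & 5.429 & 10.03
 \end{array}
 \]
 If $x$ lies between consecutive tabulated values $x_1<x_2$, then $a(x)/w(x)\geq a(x_2)/w(x_1)\geq0.168$. If $x\leq0.00012$ and $w(x)\leq21$, then again $a(x)/w(x)\geq3.536/21\geq0.168$. In these cases we are done, as $6.13\cdot0.168>1.029$.

 Suppose finally that $w=w(x)>21$. From $w\leq1+x+\log(1/x)$ we get $x<10^{-8}$, and as $\eta(x)\leq2\sqrt x$ this gives $a(x)\geq3.99$. Since $\delta=5xw/2$,
 \[
  L+2=2+\log(1/x)-\log(5w/2)\geq w+0.99-\log(5w/2)\geq0.85\,w .
 \]
 It remains to note that $6.13\cdot3.99\cdot0.85>20.7$.
\end{proof}

\subsection{The Euclidean covolume and proof of Theorem \ref{thm:euclid}}
We now apply the counting inequality to the units lying in an ellipsoid adapted to the weights $\pi_v$.

\begin{prop}\label{prop:large}
 There is an absolute constant $d_0$ such that if $d\geq d_0$ and $q\geq d^{1/9}$, then
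 \[
  \|\omega\|_2^{2/q}\geq\frac1t\,\min\Bigl\{1.02,\ \frac{20}{L+2}\Bigr\}.
 \]
\end{prop}
\begin{proof}
 In this proof $o(1)$ denotes a quantity which tends to zero as $d\to\infty$, uniformly in all other data. Let $x$ be as in Lemma \ref{lemma:numerics}, and put
 \[
  \eta=0.999\,\eta(x),\qquad\rho^2=2d^2\eta^2/m .
 \]

 We first construct a large set of units. The vectors of $W$ vanish at the places where $\pi_v=0$, so
 \[
  Q(y,z)=\sum_{\pi_v>0}\frac{y_vz_v}{\sqrt{\pi_v}}
 \]
 is positive definite on $W$. Its trace in an orthonormal basis of $W$ is $m$, so its determinant is at most $(m/q)^q$. Let $b_q$ be the volume of the Euclidean unit ball in $\bR^q$. The ellipsoid $\{y\in W:Q(y,y)\leq\rho^2\}$ then has volume at least $b_q(\rho^2q/m)^{q/2}=b_q(2d\eta^2/t)^{q/2}$. By averaging over its translates, we find a point $z\in W$ and distinct units $\al_1,\ldots,\al_N$ in the group generated by $u_1,\ldots,u_q$ such that the vectors $y_i=\LOG\al_i-z$ satisfy $Q(y_i,y_i)\leq\rho^2$, and
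 \begin{equation}\label{eqn:many}
  N\geq\frac{b_q\,(2d\eta^2/t)^{q/2}}{\|\omega\|_2}.
 \end{equation}

 Next we check the hypotheses of Proposition \ref{prop:count}. For $y\in W$ we have
 \begin{equation}\label{eqn:CS}
  \|y\|_1\leq\sqrt{m\,Q(y,y)}\leq d\eta+\frac{m\,Q(y,y)}{4d\eta}.
 \end{equation}
 Take $y=y_i-y_j$, for which $\|y\|_1=2d\,h(\al_i/\al_j)$ and $Q(y,y)\leq2\rho^2-2Q(y_i,y_j)$. This gives
 \[
  h(\al_i/\al_j)+P_{ij}\leq\eta,\quad\text{where}\quad P_{ij}=\frac{m\,Q(y_i,y_j)}{4d^2\eta},
 \]
 and $P$ is positive semidefinite. If $\sigma$ induces the place $v$, let $c_\sigma=\exp(z_v/d_v)$. By the first inequality in \eqref{eqn:CS},
 \[
  \frac1d\sum_\sigma\bigl|\log(|\sigma\al_i|/c_\sigma)\bigr|=\frac{\|y_i\|_1}{d}\leq\frac{\rho\sqrt m}{d}=\sqrt2\,\eta ,
 \]
 so we may take $b=\sqrt2\,\eta$.

 It remains to choose $k$ and $l$. For large $d$ we have $x>d^{-9/10}$, because
 \[
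  d\,\Phi(d^{-9/10})\leq d^{1/10}(2+\log d)<2q/5=d\,\Phi(x).
 \]
 Let $\lambda_0=2\sqrt{x/(1+4x)}$. Then $\lambda_0\geq d^{-9/20}$, and $\eta(x)\geq\lambda_0/3$ by \eqref{eqn:eta} and Lemma \ref{lemma:numerics}. Take $k=\lfloor xd\rfloor\geq d^{1/10}-1$ and $l=\lfloor\sqrt k\rfloor+1$. By \eqref{eqn:lambda} and \eqref{eqn:eta},
 \[
  \lambda(k,l)=(1+o(1))\lambda_0,\qquad s=\Bigl(\eta+\frac1{2d}\Bigr)e^{2\sqrt2\eta+1/d}\leq(0.999+o(1))\lambda_0 .
 \]
 Thus $\lambda(k,l)-s\geq1/d$ for large $d$, and Proposition \ref{prop:count} gives
 \[
  N\leq d^2\binom{d+k}{k}\leq d^2e^{d\Phi(x)}=d^2e^{2q/5}.
 \]
 We compare this with \eqref{eqn:many}. Since $q\geq d^{1/9}$, we have $b_q^{2/q}=(1+o(1))2\pi e/q$ and $d^{4/q}=1+o(1)$. Hence
 \[
  \|\omega\|_2^{2/q}\geq(1+o(1))\,\frac{2\pi e}{q}\cdot\frac{2d\eta^2}{t}\,e^{-4/5}
  =\frac{0.999^2+o(1)}{t}\cdot\frac{4\pi e^{1/5}\eta(x)^2}{\delta},
 \]
 and the proposition follows from Lemma \ref{lemma:numerics}.
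\end{proof}

We recall the statement to be proved.

\begin{thmB}
 For $q\geq3$ we have $\|\omega\|_2\geq c\min\{1.02,\,20/(L+2)\}^{q/2}$ with an absolute constant $c>0$. In particular, $(*_2)$ holds when $q\geq\max\{3,10^{-7}d\}$.
\end{thmB}
\begin{proof}
 By Proposition \ref{prop:small}(1), after enlarging $d_0$ we have
 \begin{equation}\label{eqn:smallrank}
  \|\omega\|_2\geq2^q\quad\text{if }d\geq d_0\text{ and }3\leq q\leq d^{1/9}.
 \end{equation}
 If $d<d_0$, then $q<d_0$, and the same proposition bounds $\|\omega\|_2$ below by an absolute constant. In the remaining case we apply Proposition \ref{prop:large} and the inequality $t\leq1$. For the last assertion, note that $20/(2+\log10^7)>1.02$.
\end{proof}

\subsection{Exponents below two and proof of Theorems \ref{thm:lp} and \ref{thm:growth}}
For $p<2$, the factor supplied by Lemma \ref{lemma:entropy} works against the logarithm in Theorem \ref{thm:euclid}.

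\begin{thmA}
 For $1\leq p\leq49/25$ and $q\geq2$ we have $\|\omega\|_p\geq c\,(1.02)^{q/2}$ with an absolute constant $c>0$.
\end{thmA}
\begin{proof}
 The case $q=2$ is Proposition \ref{prop:small}(2), so let $q\geq3$. Since $\|\omega\|_p\geq\|\omega\|_2$, Proposition \ref{prop:small}(1) and \eqref{eqn:smallrank} allow us to assume that $d\geq d_0$ and $q\geq d^{1/9}$. If $20/(L+2)\geq1.02$, the result follows from Proposition \ref{prop:large}. Otherwise that proposition, together with Lemmas \ref{lemma:entropy} and \ref{lemma:t}, gives
 \[
  \|\omega\|_p^{2/q}\geq\frac{20\,e^{E/49}}{t\,(L+2)}\geq\frac{20\,e^{E/49}}{E+2}.
 \]
 The last expression is smallest at $E=47$, where it equals $\frac{20}{49}e^{47/49}>1.06$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
 By \eqref{eqn:holder} it is enough to treat $p=1$. If $d$ is bounded or $q\leq d^{1/9}$, then Proposition \ref{prop:small}(1) gives $\|\omega\|_1\geq(c\sqrt d)^q$ for an absolute $c>0$, which is more than we need. Suppose then that $d$ is large and $q\geq d^{1/9}$, and put
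 \[
  \eta=\frac1{100}\sqrt{\frac{\delta}{L+2}} .
 \]
 We have $\eta^2d=10^{-4}q/(L+2)\geq1$ and $\log(1/\eta)\leq3(L+2)$. By Theorem \ref{thm:count}, at most $e^q$ elements of $K^\times$ have height at most $\eta$. Hence the body $2d\eta B$ contains at most $e^q$ points of $\bZ^q$. On the other hand, by Blichfeldt's principle the number of integer points in a symmetric convex body is at least $2^{-q}$ times its volume. From \eqref{eqn:reisner} we conclude that
 \[
  \|\omega\|_1\geq\frac{(2d\eta)^q}{e^q\,q!}\geq\Bigl(\frac{2\eta}{e\delta}\Bigr)^q=\left(\frac{1}{(50e)^2\,\delta\,(L+2)}\right)^{q/2}.\qedhere
 \]
\end{proof}

\subsection{Exponents above two}
We close by showing that the range of exponents in Conjecture \ref{conj} cannot be enlarged.

\begin{example}\label{ex:fail}
 Fix a number field $F$ with two independent units $\varepsilon_1,\varepsilon_2$. For $r\geq1$ choose $u_i$ with $u_i^r=\varepsilon_i$, and let $K=F(u_1,u_2)$, so that $d\leq[F:\bQ]\,r^2$. Then $\omega=\LOG u_1\wedge\LOG u_2$ has $O(r^4)$ coordinates, each of size $O(r^{-2})$. Thus $\|\omega\|_p=O(r^{4/p-2})$, which tends to zero as $r\to\infty$ whenever $p>2$.
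\end{example}

\begin{thebibliography}{99}

\bibitem{AV} S. Akhtari and J. D. Vaaler, \emph{A bound for the exterior product of $S$-units}, Algebra Number Theory \textbf{18} (2024), 1589--1617.

\bibitem{AD1} F. Amoroso and S. David, \emph{Le probl\`eme de Lehmer en dimension sup\'erieure}, J. Reine Angew. Math. \textbf{513} (1999), 145--179.

\bibitem{AD2} F. Amoroso and S. David, \emph{Covolumes, unit\'es, r\'egulateur: conjectures de D. Bertrand et F. Rodriguez-Villegas}, Ann. Math. Qu\'ebec \textbf{45} (2021), 1--18.

\bibitem{BN} A. Barg and D. Nogin, \emph{Spectral approach to linear programming bounds on codes}, Probl. Inf. Transm. \textbf{42} (2006), 77--89.

\bibitem{B} D. Bertrand, \emph{Duality on tori and multiplicative dependence relations}, J. Austral. Math. Soc. Ser. A \textbf{62} (1997), 198--216.

\bibitem{CFS} T. Chinburg, E. Friedman and J. Sundstrom, \emph{On Bertrand's and Rodriguez Villegas' higher-dimensional Lehmer conjecture}, Pacific J. Math. \textbf{321} (2022), 119--165.

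\bibitem{CF} A. Costa and E. Friedman, \emph{Ratios of regulators in totally real extensions of number fields}, J. Number Theory \textbf{37} (1991), 288--297.

\bibitem{DGS} P. Delsarte, J. M. Goethals and J. J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata \textbf{6} (1977), 363--388.

\bibitem{FS} E. Friedman and N.-P. Skoruppa, \emph{Relative regulators of number fields}, Invent. Math. \textbf{135} (1999), 115--144.

\bibitem{HV} H. A. Helfgott and A. Venkatesh, \emph{Integral points on elliptic curves and $3$-torsion in class groups}, J. Amer. Math. Soc. \textbf{19} (2006), 527--550.

\bibitem{HS} M. Hindry and J. H. Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. \textbf{93} (1988), 419--450.

\bibitem{KL} G. A. Kabatiansky and V. I. Levenshtein, \emph{Bounds for packings on a sphere and in space}, Probl. Inf. Transm. \textbf{14} (1978), 1--17.

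\bibitem{LM} T. Loher and D. Masser, \emph{Uniformly counting points of bounded height}, Acta Arith. \textbf{113} (2004), 277--297.

\bibitem{R} S. Reisner, \emph{Zonoids with minimal volume-product}, Math. Z. \textbf{192} (1986), 339--346.

\bibitem{V} J. D. Vaaler, \emph{Heights on groups and small multiplicative dependencies}, Trans. Amer. Math. Soc. \textbf{366} (2014), 3295--3323.

\bibitem{Z} R. Zimmert, \emph{Ideale kleiner Norm in Idealklassen und eine Regulatorabsch\"atzung}, Invent. Math. \textbf{62} (1981), 367--380.

\end{thebibliography}

\end{document}
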